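# Almost sure Euler hydrodynamics for attractive particle systems in random environment in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quenched, almost sure Euler limit for bounded misanthrope processes on $\mathbb Z^d$ in an ergodic environment, for every $d\ge1$. We assume no knowledge of the invariant measures, no uniform ellipticity, and only a finite first moment for the jumps. The limit always holds from local equilibrium initial states. It holds from arbitrary initial states if and only if the flux satisfies a nondegeneracy condition, which is automatic for $d=1$.

## 1. Previous results and what is new

Bahadoran, Guiol, Ravishankar and Saada [3, Theorem 2.1] consider the misanthrope process on $\mathbb Z$ with rates $\alpha(x)p(y-x)b(\eta(x),\eta(y))$. They assume that $\alpha$ is ergodic and bounded away from $0$ and $\infty$, and that $p$ has a finite third moment. They prove almost sure convergence to the entropy solution of a scalar conservation law.

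To my knowledge this is the best known result for bounded asymmetric systems with disorder. It extends [15, 1, 2]. Its method is one-dimensional, and the third moment comes from [10]; see the survey [4]. (The survey quotes the homogeneous almost sure theorem with a first moment, but the theorem quoted, [2, Theorem 2.1], assumes finite range.)

For $d\ge2$, the results I know for these systems require product invariant measures. They include Rezakhanlou's theorem for homogeneous systems [14] and that of Benjamini, Ferrari and Landim for the disordered zero-range process [5].

This paper proves the following.

1. **The limit in every dimension** (Theorem A), from local equilibrium states. This covers disordered asymmetric exclusion, $K$-exclusion, and asymmetric exclusion on a percolation cluster.
2. **A necessary and sufficient condition** for the limit to hold from all initial states, as it does in [3] (Theorem B).
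3. **The theorem of [3] with a first moment instead of a third, and without uniform ellipticity** (Corollary C).

The proof builds on Liggett's coupling argument [9], on the description of equilibria and the interpolated flux of [1, 3], and on Rezakhanlou's microscopic entropy inequality [14]. Section 6 is a compensated compactness argument in the tradition of Tartar [18] and Panov [13]. Weak limits of exact entropy solutions were studied by Panov [12]. Compensated compactness was applied to other particle systems by Fritz and Tóth [7].

## 2. Model and results

### The model

Fix $d,K\ge1$ and $P:\mathbb Z^d\setminus\{0\}\to[0,\infty)$. Put $\bar P_r=\sum_{|z|>r}|z|P(z)$, and assume $\bar P_0<\infty$.

An *environment* $\alpha$ consists of capacities $\kappa_x\in\{0,\dots,K\}$ and rates
$$b_{xy}:\{0,\dots,K\}^2\to[0,P(y-x)],\qquad x\ne y\in\mathbb Z^d.$$
Each $b_{xy}(n,n')$ is nondecreasing in $n$, nonincreasing in $n'$, and zero if $n=0$ or $n'\ge\kappa_y$. Environments form a compact space in the product topology. Let $Q$ be a law on it that is invariant and ergodic under the shifts $\tau_x$, with $\bar\kappa=E_Q\kappa_0>0$.

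Configurations satisfy $0\le\eta(x)\le\kappa_x$. A particle jumps from $x$ to $y$ at rate $b_{xy}(\eta(x),\eta(y))$.

Call $x$ *active* if $\kappa_x\ge1$. For active $x,y$, write $x\to y$ if $b_{xy}(1,\kappa_y-1)>0$. Two sites are *linked* if a directed path, possibly of length zero, leads from one of them to the other. We assume throughout:

**(I)** There is $\gamma\in\mathbb Z^d$ such that, $Q$-a.s., for all active $x,y$, the site $x$ is linked to $y+n\gamma$ for all sufficiently large $n$ for which $y+n\gamma$ is active.

Here are two classes of examples.

* Suppose $\kappa\equiv K$ and $x\to x+z$ for all $x$ and all $z$ in a fixed set generating the group $\mathbb Z^d$. Take for $\gamma$ the sum of a finite generating subset. This includes the model of [3, Theorem 2.1] and totally asymmetric models on $\mathbb Z^d$.
* Let $\kappa$ be the indicator of the infinite cluster of supercritical percolation, with positive rates in both directions along its edges. Take $\gamma=0$.

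We use the usual graphical construction. Each ordered pair $(x,y)$ carries a Poisson clock of rate $P(y-x)$ on the time axis $\mathbb R$, with independent marks uniform in $(0,P(y-x)]$. At a ring, a particle jumps if the mark is at most $b_{xy}(\eta(x),\eta(y))$. The clocks $\omega$ have law $\mathbb P$, and all processes use the same clocks.

Let $E_1$ and $E_2$ be the compact spaces of pairs $(\alpha,\eta)$ and triples $(\alpha,\eta,\xi)$. On each, the construction defines a Feller semigroup $S_t$ that commutes with shifts. Its generator $L=\sum L_{xy}$ has the continuous local functions as a core [9, Chapter I].

Let $\mathcal S_n$ be the set of shift-invariant laws on $E_n$ with $\alpha$-marginal $Q$, and let $\mathcal I_n\subset\mathcal S_n$ consist of the stationary ones. Under any such law, the spatial density $D(\eta)$ exists a.s. by the ergodic theorem.

**Proposition 1.** *Let $\mathcal R$ be the set of $c$ for which some law in $\mathcal I_1$ has $D=c$ a.s. This law $\nu^c$ is unique, shift-ergodic and continuous in $c$. The set $\mathcal R\subset[0,\bar\kappa]$ is closed and contains $0$ and $\bar\kappa$. Every $\mu\in\mathcal I_1$ equals $\int\nu^c\lambda(dc)$, where $\lambda$ is the law of $D$ under $\mu$. The function*
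$$G(c)=\nu^c(j),\qquad j(\alpha,\eta)=\sum_z z\,b_{0z}(\eta(0),\eta(z)),$$
*is $2\bar P_0$-Lipschitz on $\mathcal R$.*

Extend $G$ to $[0,\bar\kappa]$ by linear interpolation across the gaps of $\mathcal R$. For the model of [3], this is the flux defined there. The hydrodynamic equation is
$$\partial_tu+\operatorname{div}_xG(u)=0\quad\text{in }O=(0,\infty)\times\mathbb R^d.\tag{1}$$

### Results

Given initial configurations $\eta^N_0$, put $\eta^N(t,x)=\eta^N_{Nt}(\lfloor Nx\rfloor)$. We say that $v_N\to v$ *as paths* if
$$\sup_{t\le T}\Big|\int\varphi(x)\,\big(v_N(t,x)-v(t,x)\big)\,dx\Big|\to0\qquad\text{for all }T<\infty,\ \varphi\in C_c(\mathbb R^d).$$
For $v_N=\eta^N$ this is the convergence of empirical measures used in [3]. The symbol $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty$.

The sequence $(\eta_0^N)$ *has profile* $u_0$ if $\eta^N(0,\cdot)\rightharpoonup u_0$. It is *prepared with profile* $u_0:\mathbb R^d\to\mathcal R$ if there is a measurable family $\mu_x\in\mathcal S_1$ such that
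$$f\big(\tau_{\lfloor Nx\rfloor}(\alpha,\eta_0^N)\big)\rightharpoonup\mu_x(f)\ \text{ for all }f\in C(E_1),\qquad \frac1T\int_0^T\mu_xS_s\,ds\xrightarrow[T\to\infty]{}\nu^{u_0(x)}\ \text{ for a.e. }x.$$

The main case is *local equilibrium*, $\mu_x=\nu^{u_0(x)}$. Such data exist for every measurable $\mathcal R$-valued profile (Section 3). An explicit example is a fully occupied region: $\eta^N_0(x)=\kappa_x1_H(x/N)$ and $u_0=\bar\kappa1_H$, where $\partial H$ has measure zero.

There is a set $\mathbf A_0$ of environments, with $Q(\mathbf A_0)=1$, such that the following results hold for every $\alpha\in\mathbf A_0$.

**Theorem A.** *Let $d\ge1$, and let $u$ be the entropy solution of (1) with datum $u_0$.*

*(a) If $(\eta_0^N)$ is prepared with profile $u_0$, then $\mathbb P$-a.s. $\eta^N\to u$ as paths. Moreover $u\in\mathcal R$ a.e., and $\mathbb P$-a.s.*
$$f\big(\tau_{\lfloor Nx\rfloor}(\alpha,\eta^N_{Nt})\big)\rightharpoonup\nu^{u(t,x)}(f)\quad\text{in }L^\infty(O),\quad\text{for all }f\in C(E_1).$$

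*(b) For every measurable $u_0:\mathbb R^d\to[0,\bar\kappa]$ there are initial configurations for which $\mathbb P$-a.s. $\eta^N\to u$ as paths.*

Put $\Phi(\rho)=(\rho,G(\rho))\in\mathbb R^{d+1}$, and consider the condition

**(N)** If $\zeta\cdot\Phi$ is constant on an interval for some $\zeta\in\mathbb R^{d+1}\setminus\{0\}$, then $G$ is affine on that interval.

**Theorem B.** *If (N) holds, then for every sequence of initial configurations having a profile $u_0$, $\mathbb P$-a.s. $\eta^N$ converges as paths to the entropy solution with datum $u_0$. If (N) fails, there are initial configurations for which $\eta^N$ converges a.s. as paths to a function that is not even a weak solution of (1).*

For $d=1$, condition (N) holds for every $G$. This gives:

**Corollary C.** *For $d=1$, the almost sure limit holds from every initial sequence having a profile. In particular, [3, Theorem 2.1] holds when $\sum|z|p(z)<\infty$ and the disorder is only positive and bounded above.*

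Random initial data independent of the clocks are covered by Fubini's theorem.

**Sharpness and scope.** The first moment cannot be dropped. Without it the equilibrium current of totally asymmetric exclusion is infinite, and other scalings appear [16].

For $d\ge2$, both cases of Theorem B occur. Condition (N) fails for homogeneous asymmetric exclusion with nonzero drift. For an example where it holds, take $d=K=2$ and allow jumps by the $\beta$-th basis vector, $\beta=1,2$, with
$$b(1,0)=\beta,\quad b(1,1)=1,\quad b(2,0)=4,\quad b(2,1)=4-\beta.$$
The product Binomial$(2,q)$ laws are invariant, and $G(2q)=2q(1-q)\,(2,\,1+2q)$.

When (N) fails, I do not prove that slowly varying product measures give prepared data. Theorem A reduces their hydrodynamic limit to a question of convergence to equilibrium, which is not settled here.

### Cited facts

Put $\Phi_c(\rho)=\Phi(\rho\vee c)-\Phi(c)$. Its first component is $(\rho-c)^+$. Without a subscript, $\operatorname{div}$ and $\nabla$ act in $(t,x)$.

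Call $u:O\to[0,\bar\kappa]$ *entropic* if $\operatorname{div}\Phi_c(u)\le0$ in $\mathcal D'(O)$ for all $c\in[0,\bar\kappa]$, with equality for $c=0$. Since $|u-c|=2(u-c)^+-(u-c)$, these are Kružkov's inequalities. We use three facts valid for Lipschitz flux.

**(P1)** (Kružkov [8].) Each measurable $u_0$ with values in $[0,\bar\kappa]$ has a unique entropic solution $u\in C([0,\infty);L^1_{\rm loc})$. It obeys the maximum principle. With $V=\operatorname{Lip}G$, two solutions satisfy
$$\int_{|x-x_0|<r}|u(t)-\tilde u(t)|\le\int_{|x-x_0|<r+Vt}|u_0-\tilde u_0|.$$

**(P2)** (DiPerna [6]; see also [17].) Let $\lambda_{t,x}$ be a measurable family of probability measures on $[0,\bar\kappa]$. Suppose that for all $c\in[0,\bar\kappa]$ and all $0\le\varphi\in C_c^\infty(\mathbb R^{d+1})$,
$$\int_O\nabla\varphi\cdot\lambda_{t,x}(\Phi_c)\,dt\,dx+\int\varphi(0,x)(u_0(x)-c)^+dx\ge0,\tag{2}$$
with equality for $c=0$. Then $\lambda_{t,x}=\delta_{u(t,x)}$ a.e., with $u$ as in (P1).

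**(P3)** (Panov [11], for any continuous flux.) Every entropic function has an essential limit in $L^1_{\rm loc}$ as $t\downarrow0$. Hence, by (P2), an entropic function that is weakly continuous in $t\in[0,\infty)$ is the entropy solution with datum its value at $t=0$.

We also use Bernstein's inequality. A martingale $M$ started at $0$, with jumps at most $a$ in size and predictable quadratic variation at most $v$, satisfies
$$\mathbb P(\sup|M|\ge h)\le2\exp\big(-h^2/(2v+2ah)\big).\tag{3}$$

## 3. Equilibria

On $E_2$ put $w_x=(\eta(x)-\xi(x))^+$. A ring of $(x,y)$ never increases $w_x+w_y$. Indeed, if only $\eta$ jumps, monotonicity of the rates gives $\eta(x)>\xi(x)$ or $\eta(y)<\xi(y)$. The change is then
$$1_{\{\eta(y)\ge\xi(y)\}}-1_{\{\eta(x)>\xi(x)\}}\le0.$$
The case where only $\xi$ jumps is analogous, and otherwise $w$ does not change. In particular the dynamics preserves order.

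Define the continuous functions
$$J_{xy}=L_{xy}w_y,\qquad A_{xy}=-L_{xy}(w_x+w_y)\ge0,\qquad J=\sum_zzJ_{0z}.$$
Then $|J_{xy}|\le P(y-x)$, and
$$J=j(\alpha,\eta)-j(\alpha,\xi)\ \text{ if }\eta\ge\xi,\qquad J=0\ \text{ if }\eta\le\xi.\tag{4}$$

**Lemma 2.** *Let $m\in\mathcal I_2$. Then $m$-a.s., $D(\eta)\le D(\xi)$ implies $\eta\le\xi$. The same holds with $\eta$ and $\xi$ exchanged.*

*Proof.* We have $Lw_0=\sum_xJ_{x0}-\sum_y(J_{0y}+A_{0y})$. Stationarity and shift invariance give $m(A_{xy})=0$ for all $x,y$. So every $A_{xy}$ vanishes on $\operatorname{supp}m$.

If $x\to y$, let $\Theta_{xy}$ move one particle from $x$ to $y$ in each configuration where $x$ is nonempty and $y$ is not full. This is the effect of any mark at most $b_{xy}(1,\kappa_y-1)$, so it occurs at positive rate. For $e\in\operatorname{supp}m$, it follows that $\Theta_{xy}$ preserves $w_x+w_y$.

Also $\Theta_{xy}e\in\operatorname{supp}m$. Otherwise, take a continuous local $f\ge0$ vanishing on the support, with $f(\Theta_{xy}e)>0$. Then $Lf\ge0$ on the support and $Lf(e)>0$, contradicting $m(Lf)=0$.

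Suppose $e\in\operatorname{supp}m$ has $\eta(x)>\xi(x)$ and $\eta(y)<\xi(y)$ at linked sites. Let $\Gamma$ be a self-avoiding directed path joining them. Apply the maps $\Theta$ along the edges of $\Gamma$ until none changes either configuration. This terminates, since particles only advance.

Both configurations now have the following form along $\Gamma$: empty sites, then at most one partly filled site, then full sites. They are therefore ordered on $\Gamma$, and
$$\sum_\Gamma w=\Big(\sum_\Gamma(\eta-\xi)\Big)^+.$$
The moves preserved both sides. Initially the left side was strictly larger, a contradiction.

By Poincaré recurrence, $m$-a.s. $\eta(y)<\xi(y)$ implies $\eta(y+n\gamma)<\xi(y+n\gamma)$ for infinitely many $n\ge0$. By (I) and the previous paragraph, $\eta$ and $\xi$ are therefore a.s. ordered.

Finally, the event $B=\{\eta\ge\xi,\ D(\eta)\le D(\xi)\}$ is shift-invariant, so
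$$m\big[(\eta(0)-\xi(0))1_B\big]=m\big[(D(\eta)-D(\xi))1_B\big]\le0.$$
Hence $\eta=\xi$ a.s. on $B$. ∎

*Proof of Proposition 1, except ergodicity.* The dynamics conserves $D$ a.s., because the expected number of rings across the boundary of a large box in a fixed time is negligible relative to its volume. Also, under any law in $\mathcal S_1$, the shift-invariant variable $D$ is independent of $\alpha$, since $Q$ is ergodic. So for $\mu\in\mathcal I_1$, almost every conditional law $\mu(\cdot\mid D=c)$ lies in $\mathcal I_1$.

Let $\mu,\mu'\in\mathcal I_1$ have a.s. densities $c\le c'$. Couple them independently given $\alpha$, run the dynamics, and take a limit point of the time averages. This gives $m\in\mathcal I_2$ with marginals $\mu,\mu'$. By Lemma 2,
$$m\big(|\eta(x)-\xi(x)|\big)=c'-c\quad\text{for all }x.\tag{5}$$
This proves uniqueness, hence the decomposition, as well as continuity and the Lipschitz bound. The empty and full configurations show that $0,\bar\kappa\in\mathcal R$.

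Suppose $c_n\in\mathcal R$ and $c_n\to c$. Pass to a subsequence with $\nu^{c_n}\to\nu\in\mathcal I_1$. If $\bar\eta_l$ is the average of $\eta$ over $[-l,l]^d$, then (5) gives
$$\nu(|\bar\eta_l-c|)\le\nu^{c_n}(|\bar\eta_l-c_n|)+2|c_n-c|.$$
Let $l\to\infty$ and then $n\to\infty$ to obtain $c\in\mathcal R$. ∎

**Lemma 3.** *For $c\in\mathcal R$, the stationary process with marginal $\nu^c$ can be realized as a function $(\xi^c_s)_{s\in\mathbb R}$ of $(\alpha,\omega)$ that commutes with space and time shifts. The configuration $\xi_s^c$ depends only on $\alpha$ and the clocks up to time $s$. The process $(\alpha,\xi^c)$ is ergodic under spatial shifts.*

*Proof.* Construct a two-sided stationary version $(\alpha,\omega,\xi)$ by Kolmogorov extension. The clocks after time $s$ are independent of $(\alpha,\omega_{\le s},\xi_s)$. So the law of $\xi_s$ given $(\alpha,\omega)$ depends only on $(\alpha,\omega_{\le s})$.

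Let $\xi'$ be a conditionally independent copy of the trajectory $\xi$ given $(\alpha,\omega)$. Then $(\alpha,\xi_s,\xi_s')$ is independent of the clocks after $s$. Its law is shift-invariant and does not depend on $s$, so it lies in $\mathcal I_2$. By Lemma 2, $\xi_s=\xi'_s$ a.s. The conditional law of $\xi_s$ is thus a point mass.

Finally, $Q\otimes\mathbb P$ is ergodic under spatial shifts, as the product of an ergodic and a mixing system. So is its factor $(\alpha,\xi^c)$. ∎

This completes Proposition 1. Fix a countable dense set $\mathcal C\subset\mathcal R$ containing $0$ and $\bar\kappa$. By the multiparameter ergodic theorem, $Q\otimes\mathbb P$-a.s., for all $c\in\mathcal C$ and $f\in C(E_1)$,
$$f\big(\tau_{\lfloor Nx\rfloor}(\alpha,\xi^c_{Nt})\big)\rightharpoonup\nu^c(f)\quad\text{in }L^\infty(O),\text{ and for }t=0\text{ in }L^\infty(\mathbb R^d).\tag{6}$$
Let $\mathbf A_0$ be the set of $\alpha$ for which (6) holds $\mathbb P$-a.s. From now on, fix $\alpha\in\mathbf A_0$.

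Pasting realizations of the $\xi_0^c$ over macroscopic cubes gives local equilibrium data for $\mathcal C$-valued step profiles. A diagonal argument and continuity of $\nu^c$ then give such data for every measurable $\mathcal R$-valued profile.

## 4. Almost sure estimates

In this section the initial configurations are arbitrary. For $c\in\mathcal C$ put
$$e^N(t,x)=\tau_{\lfloor Nx\rfloor}(\alpha,\eta^N_{Nt},\xi^c_{Nt}),\qquad w^N=w_0(e^N).$$
We suppress $c$ from the notation. For $c=0$ we have $w^N=\eta^N$.

### Local statistics

Fix a realization of the clocks. By compactness of Young measures, every subsequence has a further subsequence along which, for all $c\in\mathcal C$ and $f\in C(E_2)$,
$$f(e^N)\rightharpoonup m_{t,x}(f),\qquad f(e^N(0,\cdot))\rightharpoonup m^0_x(f),$$
for some probability measures $m_{t,x},m_x^0$ on $E_2$. Call such a subsequence *convergent*. It may depend on the clocks.

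**Lemma 4.** *Almost surely, the following hold along every convergent subsequence.*

*(i) Almost everywhere, $m_{t,x}\in\mathcal I_2$ and $m_x^0\in\mathcal S_2$, and both have $(\alpha,\xi)$-marginal $\nu^c$.*

*(ii) For each $s\ge0$ and $f\in C(E_2)$, $f(e^N(s/N,\cdot))\rightharpoonup m^0_xS_s(f)$.*

*Proof.* Shift invariance follows from $\tau_ze^N(t,x)=e^N(t,x+z/N)$. The marginals are given by (6).

For local $f$ and $\varphi\in C_c(\mathbb R^d)$, put
$$X_s^N(f)=\int\varphi(x)f(e^N(s/N,x))\,dx,\qquad M^N_s=X_s^N(f)-X_0^N(f)-\int_0^sX^N_r(Lf)\,dr.$$
The martingale $M^N$ has jumps $O(N^{-d})$, occurring at total rate $O(N^d)$. By (3) and Borel–Cantelli, almost surely, for every $T$,
$$\sup_{s\le T}|M_s^N|\to0,\qquad N^{-1}\sup_{s\le NT}|M_s^N|\to0.\tag{7}$$
We impose (7) for $f$ in a countable core and $\varphi$ in a countable set dense in $L^1$.

The second limit gives $\int_0^t\!\int\varphi(x)\,m_{r,x}(Lf)\,dx\,dr=0$ for all $t$. Hence $m_{t,x}$ is stationary a.e., which proves (i).

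By the first limit and Arzelà–Ascoli, the measures $X^N_s$ have subsequential weak limits $X_s$, locally uniformly in $s$. They satisfy $X_s(f)=X_0(f)+\int_0^sX_r(Lf)\,dr$ on the core, hence on the domain of $L$. For $f$ in that domain, $r\mapsto X_r(S_{s-r}f)$ has derivative zero. Thus $X_s=X_0S_s$, which is (ii). ∎

By Proposition 1, the $(\alpha,\eta)$-marginal of $m_{t,x}$ is $\int\nu^\rho\lambda_{t,x}(d\rho)$. Here $\lambda_{t,x}$ is supported on $\mathcal R$ and does not depend on $c$.

By Lemma 2, under $m_{t,x}$ we have $\eta\ge\xi$ on $\{D(\eta)>c\}$ and $\eta\le\xi$ elsewhere. Using (4) and the ergodicity of each $\nu^\rho$, we obtain:
$$\text{spatial averages of }(w_0,J)\text{ converge in }L^1(m_{t,x})\text{ to }\Phi_c(D(\eta)).\tag{8}$$
In particular $m_{t,x}(w_0,J)=\lambda_{t,x}(\Phi_c)$.

### A pathwise entropy inequality

For $x,z\in\mathbb Z^d$ and $y\in\mathbb R^d$ let
$$k^N_{x,z}(y)=\frac1N\int_0^11\{Ny\in x+az+[0,1)^d\}\,da.$$
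Its integral is $N^{-d-1}$. Moreover, $-\operatorname{div}_y(z\,k^N_{x,z})$ is the indicator of $\{\lfloor Ny\rfloor=x+z\}$ minus that of $\{\lfloor Ny\rfloor=x\}$.

For a ring of $(x,x+z)$ at time $s>0$, let $\sigma\in\{-1,0,1\}$ be the resulting change of $w_{x+z}$. Define measures on $[0,\infty)\times\mathbb R^d$ by
$$\mathbf J^N=\sum_{\text{rings}}\sigma z\,\delta_{s/N}(dt)\,k^N_{x,z}(y)\,dy,\qquad 
\mathbf N_r^N=\sum_{\text{rings},\,|z|>r}|z|\,\delta_{s/N}(dt)\,k^N_{x,z}(y)\,dy.$$
Since a ring never increases $w_x+w_{x+z}$, we have for every realization
$$\partial_tw^N+\operatorname{div}_x\mathbf J^N\le0,\quad\text{with equality for }c=0.\tag{9}$$

Clearly $|\mathbf J^N|\le\mathbf N^N_0$. The ergodic theorem for the clocks gives, almost surely,
$$\mathbf N^N_r\to\bar P_r\,dt\,dy\quad\text{vaguely, for every integer }r\ge0.\tag{10}$$

By (9) with $c=0$ and (10), the paths $t\mapsto\int\varphi\,\eta^N(t)$ are asymptotically equicontinuous for $\varphi\in C_c^\infty$. Thus, almost surely:
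$$\text{every subsequence of }\eta^N\text{ has a further subsequence converging as paths to a weakly continuous limit.}\tag{11}$$
The limits take values in $[0,\bar\kappa]$, since $\eta\le\kappa$.

The next lemma replaces the actual current by its compensator. The replacement is uniform over test functions that vary on a large but fixed microscopic scale.

**Lemma 5.** *For compact $B\subset[0,\infty)\times\mathbb R^d$, let $\Psi_{N,l}$ be the set of $\mathbb R^d$-valued functions $\psi$ on $[0,\infty)\times\mathbb R^d$ that are supported in $B$ and satisfy $|\psi|\le1$ and $\operatorname{Lip}\psi\le N/l$. Almost surely, for all $B$ and all $c\in\mathcal C$,*
$$\lim_{l\to\infty}\limsup_{N\to\infty}\sup_{\psi\in\Psi_{N,l}}\Big|\int\psi\cdot d\mathbf J^N-\int\psi\cdot J(e^N)\,dt\,dx\Big|=0.$$

*Proof.* Constants $C$ depend only on $B$, $d$ and $P$. By (10) and $|J_{0z}|\le P(z)$, jumps with $|z|>r$ contribute at most $C\bar P_r$ to the upper limit.

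Partition microscopic space-time into cubes $\square$ of integer side $k$. For $|z|\le r$ put
$$M_z(\square)=\sum_{\substack{\text{rings of }(x,x+z)\text{ at time }s\\(s,x)\in\square}}\sigma\;-\;\sum_x\int1_\square(s,x)\,J_{x,x+z}(\alpha,\eta^N_s,\xi^c_s)\,ds.$$
In each term attached to $(s,x)\in\square$, replace $\psi$ by its value at a fixed point of $\square/N$. By (10), the total error is at most $C(k+r)/l$ for large $N$. What remains is bounded by
$$N^{-d-1}\sum_{|z|\le r}|z|\sum_\square|M_z(\square)|,$$
where the inner sum runs over the at most $C(N/k)^{d+1}$ cubes meeting $NB$.

For each deterministic choice of signs, $\sum_\square\pm M_z(\square)$ is the terminal value of a martingale. Its jumps are at most $1$ and its predictable quadratic variation is at most $CN^{d+1}$. By (3) and a union bound over the signs,
$$\mathbb P\Big(\sum_\square|M_z(\square)|>\delta N^{d+1}\Big)\le2^{1+C(N/k)^{d+1}}\exp\Big(-\frac{\delta^2N^{d+1}}{2C+2\delta}\Big).$$
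This is summable in $N$ if $k=k(\delta)$ is large. So the upper limit in $N$ is a.s. at most
$$C\bar P_r+C(k(\delta)+r)/l+\delta\sum_{|z|\le r}|z|.$$
Let $l\to\infty$, then $\delta\to0$, then $r\to\infty$. Countably many values of $B,\delta,r$ suffice. ∎

From now on we work on the probability-one event where Lemmas 4 and 5 and (10) hold.

## 5. Proof of Theorem A(a)

Take a convergent subsequence, $c\in\mathcal C$, and $0\le\varphi\in C_c^\infty(\mathbb R^{d+1})$. Fix $s\ge0$ and integrate (9) from time $s/N$:
$$\int\varphi(s/N,x)\,w^N(s/N,x)\,dx+\int_{t>s/N}\big(\partial_t\varphi\;w^N\,dt\,dx+\nabla_x\varphi\cdot d\mathbf J^N\big)\ge0.$$
By (10), extending the last integral to $t>0$ changes it by $o(1)$. Lemmas 4 and 5 and (8) now give
$$\int\varphi(0,x)\,m_x^0S_s(w_0)\,dx+\int_O\nabla\varphi\cdot\lambda_{t,x}(\Phi_c)\,dt\,dx\ge0,\tag{12}$$
with equality for $c=0$.

Because the data are prepared, for a.e. $x$ every limit point of $T^{-1}\int_0^Tm_x^0S_s\,ds$ lies in $\mathcal I_2$ and has marginals $\nu^{u_0(x)}$ and $\nu^c$. By Lemma 2, it gives $w_0$ the mean $(u_0(x)-c)^+$. Averaging (12) over $s\in[0,T]$ and letting $T\to\infty$ therefore yields (2) for $c\in\mathcal C$. By continuity, (2) holds for $c\in\mathcal R$.

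If $(c_-,c_+)$ is a gap of $\mathcal R$, then
$$\text{for each }\rho\in\mathcal R,\text{ the map }c\mapsto\Phi_c(\rho)\text{ is affine on }[c_-,c_+].\tag{13}$$
Indeed, it equals $0$ if $\rho\le c_-$, and $\Phi(\rho)-\Phi(c)$ if $\rho\ge c_+$. Since $u_0$ is $\mathcal R$-valued and $\lambda_{t,x}$ is supported on $\mathcal R$, (2) holds for every $c$.

By (P2), $\lambda_{t,x}=\delta_{u(t,x)}$. So $u\in\mathcal R$ a.e., and the $(\alpha,\eta)$-marginal of $m_{t,x}$ is $\nu^{u(t,x)}$. The limit does not depend on the subsequence, so the full sequence converges. By (11), $\eta^N\to u$ as paths. ∎

## 6. Weak limits of approximate entropy solutions

This section is deterministic. Call a sequence $u_N:O\to[0,\bar\kappa]$ *almost entropic* if, for each $c\in[0,\bar\kappa]$, there are locally bounded fields $Y_N^c$ tending to $0$ in $L^1_{\rm loc}(O;\mathbb R^{d+1})$ such that
$$\operatorname{div}\big(\Phi_c(u_N)+Y_N^c\big)\le0,\quad\text{with equality for }c=0.\tag{14}$$

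**Proposition 6.** *Let $u_N$ be almost entropic, with $u_N\rightharpoonup u$. Assume one of the following.*

*(i) $d\ge2$ and (N) holds.*

*(ii) There is a unit vector $\theta\in\mathbb R^d$ such that $G$ is affine on every interval where $\theta\cdot G$ is affine, and for every compact $B\subset O$,*
$$\lim_{h\to0,\ h\perp\theta}\ \limsup_N\int_B|u_N(t,x+h)-u_N(t,x)|\,dt\,dx=0.$$

*Then $u$ is entropic.*

For $d=1$, (ii) always holds, since only $h=0$ is orthogonal to $\theta$.

*Proof.* Write $y=(t,x)$, and pass to a subsequence generating a Young measure $\lambda_y$. Then $\operatorname{div}\lambda_y(\Phi_c)\le0$, with equality for $c=0$. Fix a real $\varphi\in C_c^\infty(O)$. A hat denotes the unitary Fourier transform, with variable $\zeta\in\mathbb R^{d+1}$.

**Step 1: a Fourier form of (14).** For any $c$, put $W_N=\varphi\,(\Phi_c(u_N)-\lambda_y(\Phi_c))$. We claim that
$$\big\||\zeta|^{-1}\zeta\cdot\widehat W_N\big\|_2\to0.\tag{15}$$

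The distributions in (14) are nonpositive, and they are divergences of fields bounded in $L^1_{\rm loc}$. They are therefore locally uniformly bounded measures. Hence $\mu_N=\operatorname{div}(W_N+\varphi Y_N^c)$ has uniformly bounded total variation. With $\mathsf R_\Lambda=(\Lambda^2-\Delta)^{-1/2}\operatorname{div}$,
$$\mathsf R_\Lambda W_N=(\Lambda^2-\Delta)^{-1/2}\mu_N-\mathsf R_\Lambda(\varphi Y_N^c).$$

The Bessel kernel of $(\Lambda^2-\Delta)^{-1/2}$ has $L^1$ norm $1/\Lambda$. By Mikhlin's multiplier theorem, $\mathsf R_\Lambda$ is of weak type $(1,1)$ and bounded on $L^4$, uniformly in $\Lambda$. Consequently
$$\limsup_N\|\mathsf R_\Lambda W_N\|_{L^{1,\infty}}\le C/\Lambda,\qquad\|\mathsf R_\Lambda W_N\|_4\le C.$$
Interpolation gives $\limsup_N\|\mathsf R_\Lambda W_N\|_2\le C\Lambda^{-1/3}$. This controls the norm in (15) on $\{|\zeta|\ge\Lambda\}$.

On bounded sets, $\widehat W_N\to0$ pointwise and boundedly, because $W_N\rightharpoonup0$ with fixed compact support. Letting $\Lambda\to\infty$ proves (15).

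**Step 2: differentiating in $c$.** Call $c\in(0,\bar\kappa)$ *regular* if $\Phi'(c)$ exists and $\lambda_y(\{c\})=0$ for a.e. $y$. Almost every $c$ is regular. For regular $c$ put
$$F_c(y)=\lambda_y((c,\bar\kappa]),\qquad g^N_c=\big[\varphi\,(1_{\{u_N>c\}}-F_c)\big]^{\wedge}.$$
As $\varepsilon\downarrow0$, uniformly in $\rho$,
$$\big|\varepsilon^{-1}(\Phi_c-\Phi_{c+\varepsilon})(\rho)-\Phi'(c)1_{\{\rho>c\}}\big|\le C1_{[c,c+\varepsilon]}(\rho)+o(1).$$
Apply (15) at $c$ and at $c+\varepsilon$, and then let $\varepsilon\downarrow0$. Since $\int\varphi^2\lambda_y([c,c+\varepsilon])\,dy\to0$, Plancherel's theorem gives
$$\big\||\zeta|^{-1}(\zeta\cdot\Phi'(c))\,g_c^N\big\|_2\to0.\tag{16}$$

**Step 3: an inequality for $\lambda_y$.** Suppose $G$ is not affine on $(p,q)$. We claim that for a.e. $y$,
$$\lambda_y([0,p])\,\lambda_y([q,\bar\kappa])\le\begin{cases}d\cdot\lambda_y((p,q))&\text{in case (i)},\\0&\text{in case (ii)}.\end{cases}\tag{17}$$

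*Case (i).* By (N), the vectors $\Phi'(c)$ with $c\in(p,q)$ regular span $\mathbb R^{d+1}$. Choose regular $c_0<\dots<c_d$ in $(p,q)$ giving a basis. For some $\varepsilon>0$, we can partition $\mathbb R^{d+1}\setminus\{0\}$ into cones $U_0,\dots,U_d$ with $|\zeta\cdot\Phi'(c_i)|\ge\varepsilon|\zeta|$ on $U_i$. By (16), $\|1_{U_i}g^N_{c_i}\|_2\to0$. Hence
$$\|g^N_{c_0}\|_2^2\le\sum_{i=1}^d\|g^N_{c_0}-g^N_{c_i}\|_2^2+o(1).$$
In the limit, this gives
$$\int\varphi^2F_{c_0}(1-F_{c_0})\,dy\le d\int\varphi^2\lambda_y((p,q))\,dy.$$
Since $\varphi$ is arbitrary, (17) follows.

*Case (ii).* Choose regular $c_1<c_2$ in $(p,q)$ with $\theta\cdot G'(c_1)\ne\theta\cdot G'(c_2)$. Let $\zeta^\perp$ be the component of $\zeta$ orthogonal to the plane spanned by $(1,0)$ and $(0,\theta)$. The three quantities $\zeta^\perp$, $\zeta\cdot\Phi'(c_1)$ and $\zeta\cdot\Phi'(c_2)$ vanish simultaneously only at $\zeta=0$. So we can partition $\mathbb R^{d+1}\setminus\{0\}$ into cones $U_0,U_1,U_2$ on which they have, respectively, modulus at least $\varepsilon|\zeta|$. Again $\|1_{U_i}g^N_{c_i}\|_2\to0$ for $i=1,2$.

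We show that $\|1_{U_0}g^N_{c_1}\|_2\to0$. For $d=1$, $U_0$ is empty. For $d\ge2$, use
$$|1_{\{\rho'>c_1\}}-1_{\{\rho>c_1\}}|\le1_{\{|\rho-c_1|\le\delta\}}+|\rho'-\rho|/\delta.$$
Together with (ii) and the regularity of $c_1$, this gives
$$\lim_{h\to0,\ h\perp\theta}\limsup_N\int|e^{i(0,h)\cdot\zeta}-1|^2|g^N_{c_1}|^2\,d\zeta=0.$$
The average of $|e^{i(0,h)\cdot\zeta}-1|^2$ over $\{h\perp\theta,\ |h|\le1/\Lambda\}$ is bounded below by a positive constant when $|\zeta^\perp|\ge\Lambda$. By Fatou's lemma,
$$\lim_{\Lambda\to\infty}\limsup_N\int_{|\zeta^\perp|\ge\Lambda}|g^N_{c_1}|^2\,d\zeta=0.$$
The set $U_0\cap\{|\zeta^\perp|<\Lambda\}$ is bounded, and $g^N_{c_1}\to0$ in $L^2$ on bounded sets. This proves the assertion on $U_0$.

On each cone, one of $g^N_{c_1},g^N_{c_2}$ therefore tends to zero in $L^2$, so their scalar product tends to zero. Its limit is $\int\varphi^2(1-F_{c_1})F_{c_2}\,dy$, and (17) follows.

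**Step 4: $G$ is affine on the convex hull $I_y$ of $\operatorname{supp}\lambda_y$.** For a.e. $y$, (17) holds for all rational intervals on which $G$ is not affine. By passing to subintervals, it then holds for all intervals on which $G$ is not affine. In case (ii) the assertion follows at once.

In case (i), let $r$ be interior to $I_y$. For $(p,q)=(r-\delta,r)$ or $(r,r+\delta)$, the left side of (17) stays bounded away from zero as $\delta\downarrow0$, while the right side tends to zero. So $G$ is affine on both intervals for small $\delta$.

Thus $\Phi'$ takes at most two values on $(r-\delta,r+\delta)$. Since $d+1\ge3$, some $\zeta\ne0$ is orthogonal to both. By (N), $G$ is affine on $(r-\delta,r+\delta)$. As $r$ was arbitrary, $G$ is affine on $I_y$.

**Step 5: the entropy inequalities.** Let $Z$ be the closed set consisting of $0$, $\bar\kappa$, and the points having no neighbourhood on which $G$ is affine. If $c\in Z$, then $c$ is not interior to $I_y$, so $\Phi_c$ is affine on $I_y$. Hence $\lambda_y(\Phi_c)=\Phi_c(u(y))$. This gives $\operatorname{div}\Phi_c(u)\le0$, with equality for $c=0$.

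Otherwise $c$ lies in a component $(p,q)$ of $[0,\bar\kappa]\setminus Z$, on which $\Phi'$ is a constant vector $a$. Put $v=(u\vee p)\wedge q$ and $\mu=-\operatorname{div}\Phi_q(u)\ge0$. Then
$$\Phi_p(u)=\Phi_q(u)+(v-p)\,a,\qquad\Phi_c(u)=\Phi_q(u)+(v-c)^+a.$$
The first identity gives $a\cdot\nabla v\le\mu$. After mollification,
$$a\cdot\nabla(v_\varepsilon-c)^+=1_{\{v_\varepsilon>c\}}\,a\cdot\nabla v_\varepsilon\le\mu_\varepsilon.$$
Letting $\varepsilon\to0$ gives $a\cdot\nabla(v-c)^+\le\mu$. By the second identity, $\operatorname{div}\Phi_c(u)\le0$. ∎

## 7. Proofs of Theorem B and Theorem A(b)

### Sufficiency of (N)

Let the initial configurations have profile $u_0$. Take a convergent subsequence along which also $\eta^N\to u$ as paths, as in (11). By (P3), it suffices to show that $u$ is entropic. By Proposition 6, it suffices to construct an almost entropic sequence with weak limit $u$.

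Extend $G$ by $G(\bar\kappa)=0$ to $[\bar\kappa,K]$. Let $\mathsf X_l$ be convolution in space with a smooth, compactly supported probability density at scale $l^2/N$. Let $\mathsf T_l$ be a smooth average over the times $[t,t+l/N]$. Put $v=\mathsf X_l\eta^N$.

Write $f\approx g$ if $\lim_l\limsup_N\|f-g\|_{L^1(B)}=0$ for every compact $B\subset O$. For $c\in\mathcal C$ we claim:
$$\operatorname{dist}(v,\mathcal R)\approx0,\qquad\mathsf X_l\big(w^N,J(e^N)\big)\approx\Phi_c(v),\tag{18}$$
$$\mathsf T_l\Phi_c(v)\approx\Phi_c(v),\qquad\mathsf T_l\mathsf X_l\mathbf J^N\approx\mathsf T_l\mathsf X_lJ(e^N).\tag{19}$$

*Proof of (18).* Up to a uniform error $O(l^{-2})$, $\mathsf X_l[f(e^N)]$ is a finite weighted spatial average of $f$, evaluated at $e^N(t,x)$. The weights do not depend on $N$, and they become shift-invariant in $\ell^1$ as $l\to\infty$. Letting $N\to\infty$ turns the norms in (18) into integrals under $m_{t,x}\,dt\,dx$. These tend to zero as $l\to\infty$, by the mean ergodic theorem, (8), and the fact that $D(\eta)\in\mathcal R$ a.s.

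*Proof of (19).* By (9) with $c=0$, $\partial_tv=-\operatorname{div}_x\mathsf X_l\mathbf J^N$. By (10), this has total variation $O(N/l^2)$ on compact sets. A time shift of at most $l/N$ thus changes $v$ by $O(1/l)$ in $L^1(B)$, which gives the first relation.

The adjoint of $\mathsf T_l\mathsf X_l$ maps functions bounded by $1$ to functions bounded by $1$ with Lipschitz constant $O(N/l)$. The second relation follows from Lemma 5 by duality.

Let $u_{N,l}$ be the smallest point of $\mathcal R$ nearest to $v$. Combining (18) and (19),
$$\mathsf T_l\mathsf X_l(w^N,\mathbf J^N)\approx\Phi_c(u_{N,l}).$$
By (9), the left side is a locally bounded field with nonpositive divergence, and with zero divergence if $c=0$.

Choose $l_N\to\infty$ slowly enough, and put $u_N=u_{N,l_N}$. Then $u_N\rightharpoonup u$, and (14) holds for all $c\in\mathcal C$. Since $\Phi_c(\rho)$ is Lipschitz in $c$ uniformly in $\rho$, a diagonal argument extends (14) to $c\in\mathcal R$. Since $u_N$ is $\mathcal R$-valued, (13) extends it to all $c$. So $u_N$ is almost entropic.

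This proves the first half of Theorem B, and Corollary C. ∎

### Proof of Theorem A(b)

Call a path *attainable* if it is the almost sure limit, as paths, of $\eta^N$ for some sequence of initial configurations.

*The set of attainable paths is closed.* Let $\operatorname{dist}$ metrize convergence as paths. Suppose $v^k\to v$, and $\eta^{N,k}\to v^k$ a.s. for each $k$. Choose strictly increasing $N_k$ with
$$\mathbb P\Big(\sup_{N\ge N_k}\operatorname{dist}(\eta^{N,k},v^k)>1/k\Big)\le2^{-k}.$$
Use the $k$-th initial sequence for $N_k\le N<N_{k+1}$. By Borel–Cantelli, the resulting sequence converges a.s. to $v$.

By closedness and (P1), we may assume that $u_0$ is constant on the cubes of a grid.

For each rational interval on which $G$ is not affine, the vectors $\theta$ making $\theta\cdot G$ affine there form a proper subspace of $\mathbb R^d$. Choose a unit vector $\theta$ outside these countably many subspaces. Define the striped sets
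$$H_k=\{x:\ \operatorname{frac}(k\,\theta\cdot x)<u_0(x)/\bar\kappa\}.$$
Let $u^k$ be the entropy solution with datum $\bar\kappa1_{H_k}$. It is attainable by Theorem A(a), since $\partial H_k$ has measure zero.

We have $\bar\kappa1_{H_k}\rightharpoonup u_0$. For $h\perp\theta$ and every ball $B$,
$$\int_B\bar\kappa\,|1_{H_k}(x+h)-1_{H_k}(x)|\,dx\ \xrightarrow[k\to\infty]{}\ \int_B|u_0(x+h)-u_0(x)|\,dx.$$
By the contraction in (P1), the sequence $u^k$ satisfies hypothesis (ii) of Proposition 6.

By (1), the paths $u^k$ are weakly equicontinuous. Every limit path is weakly continuous, starts from $u_0$, and is entropic by Proposition 6. By (P3) it equals $u$. Hence $u$ is attainable. ∎

### Necessity of (N)

Suppose $\zeta\ne0$ and $\zeta\cdot\Phi$ is constant on $[p,q]$, while $G$ is not affine there. The spatial part of $\zeta$ is then nonzero. Choose $\rho,r\in[p,q]$ and a unit vector $\theta$ such that $g=\theta\cdot G$ satisfies
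$$g\Big(\frac{\rho+r}2\Big)\ne\frac{g(\rho)+g(r)}2.\tag{20}$$

Let $u$ be the entropy solution with datum $\rho$ on $\{\theta\cdot x<0\}$ and $r$ elsewhere. It takes values in $[p,q]$ and depends only on $(t,\theta\cdot x)$. Let $\beta_k(t,x)$ be the indicator that $\lfloor k\,\zeta\cdot(t,x)\rfloor$ is even, and put
$$u^k=\beta_ku+(1-\beta_k)r.$$

For every $c$, the field $W=\Phi_c(u)-\Phi_c(r)$ is orthogonal to $\zeta$. So $\operatorname{div}(\beta W)=\beta\operatorname{div}W$ for every smooth function $\beta$ of $\zeta\cdot(t,x)$. Approximating $\beta_k$ by nonnegative smooth functions of this kind gives
$$\operatorname{div}\Phi_c(u^k)=\operatorname{div}(\beta_kW)\le0,$$
with equality for $c=0$. Thus $u^k$ is an entropy solution, and it is attainable by Theorem A(b). As $k\to\infty$, $u^k$ converges as paths to $v=(u+r)/2$, which is therefore attainable.

Along a line in direction $\theta$, conservation of mass and finite propagation speed give $\int(u(t)-u(0))=t\,(g(\rho)-g(r))$. The corresponding integral for $v$ is half of this. If $v$ were a weak solution of (1), that integral would also equal $t\,\big(g(\frac{\rho+r}2)-g(r)\big)$. This contradicts (20), and completes the proof of Theorem B. ∎
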